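\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Riley}{\mathcal{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Sieg}{\mathfrak{S}}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\AH}{\mathrm{AH}}
\newcommand{\QF}{\mathrm{QF}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\tr}{\operatorname{tr}}
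\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Boundaries of deformation spaces]{The boundaries of the Riley slice and of quasi-Fuchsian space have measure zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 30F40, 57K32; Secondary 37F32, 28A78}

\begin{abstract}
The hyperbolic $2$-bridge link groups and the Heckoid groups accumulate on the boundary of the Riley slice. We prove that this boundary has Hausdorff dimension less than $2$. We also prove that, for a closed orientable surface of any genus $g\ge2$, almost every discrete faithful representation of its fundamental group in $\PSL(2,\CC)$ is quasi-Fuchsian. In particular, the boundary of quasi-Fuchsian space has Lebesgue measure zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $\omega$ be a non-zero complex number and let $G_\omega$ be the subgroup of $\PSL(2,\CC)$ generated by
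\[
A=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
B_\omega=\begin{pmatrix}1&0\\ \omega&1\end{pmatrix}.
\]
The Heckoid groups arose from Riley's attempt to find all $\omega$ for which $G_\omega$ is discrete \cite{Riley}. These parameters are now classified.
\begin{enumerate}
\item[(i)] The free discrete groups form the closure of the \emph{Riley slice} $\Riley$, whose boundary is a Jordan curve (Ohshika and Miyachi \cite{OM}; see also \cite{KS}).
\item[(ii)] The other discrete groups are the hyperbolic $2$-bridge link groups and the Heckoid groups. This was announced by Agol and proved in \cite{AOPSY}. See \cite{MS} for a version with elliptic generators.
\end{enumerate}
Lee and Sakuma \cite{LS} determined which simple loops on the $2$-bridge sphere are trivial in an even Heckoid group, and thereby located these groups in the Farey tessellation.

The classification does not tell us how large the curve $\partial\Riley$ is. The same problem remains for surface groups after the ending lamination theorem \cite{BCM}: the groups on the boundary of quasi-Fuchsian space are labelled by laminations, but the labelling carries no information on Lebesgue measure. In Sullivan's dictionary these boundaries correspond to the boundary of the Mandelbrot set, which has Hausdorff dimension $2$ by Shishikura \cite{Shishikura}.

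Our aim is to show that such degenerate groups are rare. We prove that $\partial\Riley$ has Hausdorff dimension less than $2$ (Theorem~\ref{thm:riley}), and that the boundary of quasi-Fuchsian space has measure zero in every genus (Theorem~\ref{thm:qf}). The second statement is a necessary condition for Goldman's conjecture that the mapping class group acts ergodically on the complement of quasi-Fuchsian space (see \cite{CanarySurvey}). The closest earlier results known to us are Miyachi's description of the cusps of one-dimensional deformation spaces \cite{Miyachi}, and the theorem of Souto and Storm that the action is not properly discontinuous near the boundary \cite{SS}. As far as we know, even the vanishing of the area of $\partial\Riley$ is new.

The two proofs share one idea. The traces of the simple loops that exit a degenerate end stay bounded, while their derivatives grow exponentially. We use them to magnify the parameter space, and we find that a definite part of the magnified picture consists of non-discrete groups. This is the renormalization picture of McMullen \cite{McMullen}; see also \cite{Kapovich, BB} and, for the dynamics on Markoff surfaces, \cite{Cantat}. The difficulty is that we cannot assume bounded geometry. For the Riley slice we overcome it with a monotone Hermitian form, in the spirit of Neumann and Zagier \cite{NZ}, which comes from the geometric triangulations of $2$-bridge link complements \cite{SW, GF}. For closed surfaces we use the invariant volume of the character variety, and an unfolding argument like that of Mirzakhani \cite{Mirzakhani}.

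The sections are arranged as follows. Section~\ref{sec:results} states the results. Section~\ref{sec:markoff} reviews Markoff maps, Section~\ref{sec:expansion} estimates their derivatives, and Section~\ref{sec:proof1} proves Theorem~\ref{thm:riley}. Sections~\ref{sec:measure} and~\ref{sec:returns} treat closed surface groups, and Section~\ref{sec:proof2} proves Theorem~\ref{thm:qf}. The last three sections can be read independently of Sections~\ref{sec:markoff}--\ref{sec:proof1}.

\section{Main results}
\label{sec:results}

The Riley slice $\Riley$ is the interior of the set of $\omega$ for which $G_\omega$ is discrete and free of rank $2$.

Let $S$ be a closed oriented surface of genus $g\ge2$, and let $\XX$ be the $\SL(2,\CC)$-character variety of $\pi_1(S)$. Its irreducible characters form a complex manifold of dimension $6g-6$, so Lebesgue null sets are well defined. Let $\AH\subset\XX$ be the set of characters whose projections to $\PSL(2,\CC)$ are discrete and faithful, and let $\QF\subset\AH$ be the set of quasi-Fuchsian ones. The set $\AH$ is closed and $\QF$ is open. Every discrete faithful representation in $\PSL(2,\CC)$ lifts, so nothing is lost by working in $\SL(2,\CC)$.

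\begin{question}
How large are the sets $\partial\Riley$ and $\AH-\QF$?
\end{question}

\begin{theorem}
\label{thm:riley}
The boundary of the Riley slice has Hausdorff dimension strictly less than $2$.
\end{theorem}

Only countably many groups $G_\omega$ are non-free. Together with (i), this gives the following.

\begin{corollary}
The set of $\omega\notin\Riley$ for which $G_\omega$ is discrete has Hausdorff dimension strictly less than $2$. In particular, this holds for the closure of the set of parameters of hyperbolic $2$-bridge link groups and Heckoid groups.
\end{corollary}

\begin{theorem}
\label{thm:qf}
For every $g\ge2$, the set $\AH-\QF$ has Lebesgue measure zero. In particular, so does $\partial\QF$.
\end{theorem}

The holonomy map from the space of projective structures on $S$ is a local biholomorphism \cite{Hejhal}, and it sends the boundary of every Bers slice into $\AH-\QF$. So Fubini's theorem gives the following.

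\begin{corollary}
For almost every Riemann surface $X$ of genus $g\ge2$, the image of the Bers embedding of Teichm\"uller space in the space of holomorphic quadratic differentials on $X$ has boundary of measure zero.
\end{corollary}

\begin{remark}
(1) The proof of Theorem~\ref{thm:riley} uses compactness and gives no numerical bound.

(2) The proof of Theorem~\ref{thm:qf} uses a measure invariant under the mapping class group. It does not apply to Schottky space or to an individual Bers slice, and we make no claim about them.
\end{remark}

\begin{convention}
We write $P\lesssim P'$ if $P\le CP'$ for a constant $C$, and $P\asymp P'$ if $P\lesssim P'\lesssim P$. The letters $c,C$ denote positive constants that may change from line to line. In Sections~\ref{sec:markoff}--\ref{sec:proof1} all constants are absolute unless a dependence is indicated.
\end{convention}

\section{Markoff maps and review of basic facts}
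\label{sec:markoff}

A \emph{Markoff map} is a function $\phi:\QQ\cup\{\infty\}\to\CC$ whose values $x,y,z$ on each Farey triangle satisfy
\[
\kappa(x,y,z):=x^2+y^2+z^2-xyz=0,
\]
and whose values $x,y,z$ and $x,y,z'$ on adjacent triangles satisfy $z+z'=xy$. It follows that
\begin{equation}
\label{eq:ptolemy}
zz'=x^2+y^2 .
\end{equation}
A Markoff map is determined by its values on any one triangle.

For $t\in\CC$, let $\phi_t$ be the Markoff map with $\phi_t(\infty)=0$, $\phi_t(0)=t$ and $\phi_t(1)=it$. For $s\in\QQ$, the value $\phi_t(s)$ is a non-constant polynomial in $t$. Put $\omega=-t^2$. The simple loop $\alpha_s$ of slope $s$ on the Conway sphere is represented in $G_\omega$ by an element $Aw$ of trace $2-\phi_t(s)^2$, where $w$ is conjugate to a generator or its inverse (see \cite{ASWY, LS, LS2}). The lower left entry of $w$ is therefore $-\phi_t(s)^2$, and Shimizu's lemma gives the following.

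\begin{lemma}
\label{lem:shimizu}
If $G_{-t^2}$ is discrete, then for each $s$ either $\phi_t(s)=0$ or $|\phi_t(s)|\ge1$.
\end{lemma}

We call $t$ a \emph{link parameter of slope $r$}, where $0<r<1$, if $G_{-t^2}$ is the holonomy group of the hyperbolic $2$-bridge link $K(r)$ and $(A,B_\omega)$ is its upper meridian pair. Then $\phi_t(r)=0$. Also $1\le|t|\le2$, because the group is discrete and not free.

\begin{lemma}
\label{lem:link}
Let $t$ be a link parameter of slope $r$. There is a sign $\epsilon=\pm1$ such that every Farey edge $\langle s,s'\rangle$ with $s<s'$ that separates $\infty$ from $r$ satisfies
\begin{equation}
\label{eq:ladder}
\min\{|\phi_t(s)|,|\phi_t(s')|\}\le2,
\qquad
\epsilon\,\im\frac{\phi_t(s)^2}{\phi_t(s')^2}\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
By Bowditch \cite[Theorem~1]{Bowditch}, the slopes with $|\phi_t|\le2$ span a connected subgraph of the Farey graph. It contains $\infty$ and $r$, which gives the first inequality.

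The Sakuma--Weeks triangulation \cite{SW} has a pair of tetrahedra for each separating edge other than the first and the last. With a normalization common to all edges, their shape parameter is $-\phi_t(s)^2/\phi_t(s')^2$ (see \cite{ASWY, LS2}). By Gu\'eritaud and Futer \cite[Appendix]{GF}, all these tetrahedra are positively oriented. On the first and last edges the ratio in \eqref{eq:ladder} is $-1$.
\end{proof}

Let $\KK$ be the set of accumulation points of the link parameters. It is compact, and the conclusion of Lemma~\ref{lem:shimizu} holds at each of its points.

\begin{lemma}
\label{lem:accumulate}
We have $\partial\Riley\subset\{-t^2 : t\in\KK\}$.
\end{lemma}

\begin{proof}
By \cite{OM}, the cusp groups, in which some $\alpha_r$ with $0<r<1$ is parabolic, are dense in $\partial\Riley$. The convex core of such a group is bounded by two totally geodesic thrice-punctured spheres. Gluing these to each other gives the complete hyperbolic structure on the complement of the augmented link $K(r')\cup\alpha_r$, where $r'$ is a Farey neighbour of $r$. The $1/k$-fillings of $\alpha_r$ are $2$-bridge link complements, with distinct slopes converging to $r$. By Thurston's hyperbolic Dehn filling theorem \cite{Thurston}, their parameters converge to that of the cusp group.
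\end{proof}

For an irrational $\lambda\in(0,1)$, the \emph{ladder} of $\lambda$ is the sequence of Farey triangles $\sigma_0=\langle0,1,\infty\rangle,\sigma_1,\sigma_2,\dots$ crossed by the geodesic from $\infty$ to $\lambda$. Its \emph{edges} are the edges $\sigma_j\cap\sigma_{j+1}$.

\begin{definition}
A point $t\in\KK$ is \emph{admissible} if $|\phi_t(s)|\ge1$ for all $s\in\QQ$, and there are an irrational $\lambda\in(0,1)$ and a sign $\epsilon$ such that \eqref{eq:ladder} holds on every edge of the ladder of $\lambda$. We fix one such pair $(\lambda,\epsilon)$ for each admissible $t$.
\end{definition}

\begin{lemma}
\label{lem:admissible}
The points of $\KK$ that are not admissible form a set of Hausdorff dimension at most $1$.
\end{lemma}

\begin{proof}
The set of $t$ with $\phi_t(s)\in[-2,2]$ for some $s\in\QQ$ has dimension $1$. Let $t\in\KK$ lie outside it. Then $|\phi_t|\ge1$ on $\QQ$. Write $t=\lim t_k$, where the $t_k$ are link parameters with a common sign and with distinct slopes $r_k$ converging monotonically to some $\lambda$. If $\lambda$ is irrational, then \eqref{eq:ladder} passes to the limit and $t$ is admissible.

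Suppose that $\lambda$ is rational, and put $x=\phi_t(\lambda)\notin[-2,2]$. The values on the successive neighbours of $\lambda$ are $y_j=\alpha\nu^j+\beta\nu^{-j}$, where $\nu+\nu^{-1}=x$ and $\alpha\beta=x^2/(x^2-4)\ne0$. So there is $j_0$ such that $|y_j|>2$ for all $|j|\ge j_0$, at all parameters near $t$. For large $k$, the slope $r_k$ is one of these neighbours, or is separated from $\infty$ by an edge joining two of them. This contradicts $\phi_{t_k}(r_k)=0$ or Lemma~\ref{lem:link}.
\end{proof}

\section{Expansion along the ladder}
\label{sec:expansion}

Throughout this section $t$ is admissible and $\phi=\phi_t$. A \emph{tangent vector} is a solution $\dot\phi$ of the linearized Markoff relations at $\phi$. It is determined by its values on any triangle $\sigma$, and $\|\dot\phi\|_\sigma$ denotes their Euclidean norm. If $\sigma$ has vertices $s_1<s_2<s_3$, put $\xi_i=\dot\phi(s_i)/\phi(s_i)$ and
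\[
Q_\sigma(\dot\phi)=\epsilon\,\im\bigl(\overline{(\xi_2-\xi_1)}\,(\xi_3-\xi_1)\bigr).
\]
This Hermitian form depends only on the cyclic order of the vertices.

\begin{lemma}
\label{lem:monotone}
For every tangent vector, $Q_{\sigma_j}$ is non-decreasing for $j\ge1$. For $\dot\phi=d\phi_t/dt$ it is non-negative.
\end{lemma}

\begin{proof}
Let $x,y$ be the values at the left and right endpoints of $\sigma_j\cap\sigma_{j+1}$, and let $\xi,\eta$ be their logarithmic derivatives. Let $\zeta_-,\zeta_+$ be the logarithmic derivatives at the remaining vertices of $\sigma_j,\sigma_{j+1}$. By \eqref{eq:ptolemy},
\begin{equation}
\label{eq:linear}
\zeta_-+\zeta_+=2p\xi+2(1-p)\eta,\qquad p=\frac{x^2}{x^2+y^2}.
\end{equation}
The cyclic orders on the two triangles are $(\xi,\eta,\zeta_-)$ and $(\xi,\zeta_+,\eta)$. Hence
\begin{equation}
\label{eq:increment}
Q_{\sigma_{j+1}}-Q_{\sigma_j}
=-\epsilon\,\im\bigl(\overline{(\eta-\xi)}(\zeta_-+\zeta_+-2\xi)\bigr)
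=2\epsilon\,(\im p)\,|\eta-\xi|^2 .
\end{equation}
This is non-negative by \eqref{eq:ladder}. For $d\phi_t/dt$, the logarithmic derivatives at $0$ and $1$ are equal, so $Q_{\sigma_1}=0$.
\end{proof}

\begin{lemma}
\label{lem:window}
For each $K$ there are $c(K)>0$ and $j(K)$ with the following property. Suppose that $j\ge j(K)$ and that $|\phi|\le K$ on one of the triangles $\sigma\in\{\sigma_j,\dots,\sigma_{j+8}\}$. Then every tangent vector satisfies
\[
Q_{\sigma_{j+8}}(\dot\phi)-Q_{\sigma_j}(\dot\phi)\ge c(K)\|\dot\phi\|_\sigma^2 .
\]
\end{lemma}

\begin{proof}
Suppose not, and take counterexamples with $j\to\infty$ and $c\to0$. Move the nine triangles to a fixed position by $\PSL(2,\ZZ)$ and pass to a limit. The image of $\infty$ leaves every finite set of slopes. So we obtain a Markoff map $\phi$ with $|\phi|\ge1$ everywhere and $|\phi|\le2$ somewhere, and a non-zero tangent vector for which \eqref{eq:increment} vanishes on eight consecutive edges. Each of these edges is \emph{flat}, meaning that $x^2/y^2$ is real, or \emph{balanced}, meaning that $\xi=\eta$.

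\medskip
\noindent\textbf{Step 1.} \emph{Two consecutive edges are not both balanced.}

Otherwise the three logarithmic derivatives on a triangle have a common value $\xi$. Differentiating $\kappa=0$ gives $2\xi=3\xi$, so $\dot\phi=0$.

\medskip
\noindent\textbf{Step 2.} \emph{Two consecutive edges are not both flat.}

Otherwise the ratios of $x^2,y^2,z^2$ on a triangle are real. From $(x^2+y^2+z^2)^2=x^2y^2z^2$ we see that the squares themselves are real, and then so is $xyz$. By \eqref{eq:ptolemy}, either all values of $\phi$ are real, or each triangle carries one real and two imaginary values.

In the first case, the discriminant of $\kappa$ in $y$ gives $(x^2-4)z^2\ge4x^2>0$. So $|\phi|>2$ everywhere, a contradiction.

In the second case, consider a real value $z$ and the values $iy_k$ on its neighbours. After changing signs we may assume that $z>0$. Then
\[
y_{k-1}+y_{k+1}=zy_k,\qquad y_k^2+y_{k+1}^2-zy_ky_{k+1}=z^2 .
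\]
The real sequence $y_k$ changes sign. Indeed, it oscillates if $z<2$, it is a non-constant arithmetic progression if $z=2$, and it equals $\alpha\nu^k+\beta\nu^{-k}$ with $\alpha\beta=z^2/(4-z^2)<0$ if $z>2$. Choose $k$ with $y_ky_{k+1}<0$. The value $z'$ opposite to $z$ across this edge is real, and
\[
|z'|=(y_k^2+y_{k+1}^2)/z=z-|y_ky_{k+1}|\le z-1 .
\]
This descent cannot continue for ever, a contradiction.

\medskip
\noindent\textbf{Step 3.}
By Steps 1 and 2, the two types alternate and no edge has both. So there are seven consecutive edges $e_1,\dots,e_7$ of which the odd ones are balanced and the even ones are flat.

Consider an even edge. Each of $\zeta_\pm$ equals $\xi$ or $\eta$, and $\xi\ne\eta$. Since $p\ne0,1$, equation \eqref{eq:linear} forces $p=1/2$. Thus $x^2=y^2$ on $e_2,e_4,e_6$.

Now consider $e_3$ or $e_5$, with values $x,y$ and opposite values $z,z'$. Each of $z^2,z'^2$ equals $x^2$ or $y^2$. If $z^2=z'^2$, then \eqref{eq:ptolemy} makes the edge flat. Hence $(x^2+y^2)^2=x^2y^2$, and so $|x|=|y|=|z|=|z'|$.

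It follows that all four values on the two triangles containing $e_4$ have the same modulus. But on $e_4$ we have $x^2=y^2$, so $|zz'|=2|x|^2$, a contradiction.
\end{proof}

Write $\lambda=[a_0,a_1,\dots]=1/(a_0+1/(a_1+\cdots))$, with convergents $s_{-1}=\infty$, $s_0=0$, $s_1=1/a_0,\dots$. The \emph{$n$-th fan} consists of the $a_n$ triangles of the ladder between the edges $\langle s_{n-1},s_n\rangle$ and $\langle s_n,s_{n+1}\rangle$. Fix $n$ and put $a=a_n$ and $x=\phi(s_n)$. Let $y_k$ be the values on the neighbours of $s_n$, numbered so that $y_0=\phi(s_{n-1})$ and $y_a=\phi(s_{n+1})$. Then
\[
Y_k:=\begin{pmatrix}y_k\\y_{k+1}\end{pmatrix}=M^kY_0,
\qquad M=\begin{pmatrix}0&1\\-1&x\end{pmatrix}.
\]
We set
\[
X_n=(x,y_0,y_1)\in\CC^3,\qquad v_n=\frac{dX_n}{dt}.
\]
The map $t\mapsto X_n$ is a polynomial that depends only on $a_0,\dots,a_{n-1}$. We have $X_{n+1}=F_n(X_n)$, where $F_n(x,y_0,y_1)=(y_a,x,y_{a+1})$. This $F_n$ is a polynomial automorphism of $\CC^3$ that preserves $\kappa$ and has Jacobian $\pm1$. In particular, $v_n\ne0$.

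Let $n\ge1$. If $|x|>2$, then $|y_0|,|y_1|\le2$ by \eqref{eq:ladder}, and $\kappa=0$ gives $|x|\le6$. So $|\phi(s_n)|\le6$ in all cases. Using $\kappa=0$ once more, we get
\begin{equation}
\label{eq:bounded}
\|X_n\|\lesssim1\qquad(n\ge2).
\end{equation}

The next lemma controls long fans.

\begin{lemma}
\label{lem:fan}
There are $n_0$ and $a_*$ such that the following hold for $n\ge n_0$.
\begin{enumerate}
\item[(1)] For each $R$, the map $F_n$ is bounded by a constant $C(R)$ on the ball of radius $Ra^{-3}$ about $X_n$.
\item[(2)] If $a\ge a_*$, then $x=\pm2\cos(\pi j/a)+O(a^{-3})$ for an integer $j$ with $1\le j\lesssim1$.
\item[(3)] If $a\ge a_*$, then $|dx/dt|\gtrsim\|v_n\|$.
\item[(4)] $\|v_{n+1}\|\asymp a^3\|v_n\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For bounded $a$, assertions (1) and (4) follow from \eqref{eq:bounded}. So we assume that $a$ is large. Write $x=\pm2\cosh\ell$ with $|\im\ell|\le\pi/2$. Then $\ell$ is bounded and $|\sinh\ell|\asymp|\ell|$. We have
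\begin{equation}
\label{eq:power}
M^k=U_k\Bigl(M-\frac x2\Bigr)+\frac{\tr M^k}{2},
\qquad U_k=\pm\frac{\sinh k\ell}{\sinh\ell},\quad \tr M^k=\pm2\cosh k\ell .
\end{equation}
The matrix with columns $Y_k,Y_{k+1}$ has determinant $x^2$ and equals $M^k$ times the one for $k=0$. Since $|x|\ge1$, it follows that
\[
\|Y_k\|\asymp\|M^k\|\asymp1+|U_k| .
\]

Let $\tau$ be the tangent vector with $\dot x=0$ and $\dot Y_k=(M-x/2)Y_k$. Up to a factor $1/2$ and a rotation, $\dot Y_k$ is the gradient of $\kappa$ in the variables $Y_k$. The product of this gradient with $Y_k$ is $-2x^2$. So $\|\dot Y_k\|\gtrsim1/\|Y_k\|$. Write $Q_k$ for the form on the triangle carrying $x,y_k,y_{k+1}$. This triangle belongs to the ladder for $0\le k\le a$.

(2) By \eqref{eq:bounded}, $U_a$ is bounded. Hence $\ell\ne0$, and there is an integer $j$ with
\begin{equation}
\label{eq:resonance}
|a\ell-i\pi j|\lesssim|\ell| .
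\end{equation}
As $a$ is large, $j\neq0$. Changing the sign of $\ell$, we may assume that $1\le j\le a$. Then $|\ell|\asymp j/a$.

For each integer $0<h<j$, the index $k=\lfloor ha/j\rfloor$ satisfies $|k\ell-i\pi h|\lesssim|\ell|$, so $Y_k$ is bounded. These indices are distinct. For each of them with $k\le a-8$, Lemma~\ref{lem:window} gives $Q_{k+8}(\tau)-Q_k(\tau)\gtrsim1$. On the other hand, $Q_k(\tau)$ is non-decreasing, and it is bounded at $k=0$ and $k=a$. Therefore $j\lesssim1$. Now \eqref{eq:resonance} gives $\ell=i\pi j/a+O(a^{-2})$, which implies (2).

(1) Let $|x'-x|\le Ra^{-3}$, where $a$ is large in terms of $R$. Since $|\sinh\ell|\asymp1/a$, the corresponding $\ell'$ satisfies $|\ell'-\ell|\lesssim Ra^{-2}$. So $|a\ell'-i\pi j|\lesssim(1+R)/a$. By \eqref{eq:power}, the matrix $M^a$ at $x'$ has norm $\lesssim1+R$. As $F_n$ is linear in $Y_0$, assertion (1) follows.

(3) Take $k=\lfloor a/2j\rfloor$, so that $\|Y_k\|\asymp a$. For the vector $\tau$ we have
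\[
\dot y_k^{\,2}=(y_{k+1}-xy_k/2)^2=(x^2/4-1)y_k^2-x^2=O(1),
\]
and likewise $\dot y_{k+1}=O(1)$. Hence $|y_k|\asymp|y_{k+1}|\asymp a$ and $Q_k(\tau)=O(a^{-2})$. By Lemma~\ref{lem:window},
\[
Q_0(\tau)\le Q_k(\tau)-c\le-c/2 .
\]
Put $x_t=dx/dt$. The gradient of $\kappa$ in $Y_0$ is bounded below, so $v_n=\beta\tau+O(|x_t|)$ for some $\beta\in\CC$. By Lemma~\ref{lem:monotone},
\[
0\le Q_0(v_n)\le-\tfrac c2|\beta|^2+C|\beta||x_t|+C|x_t|^2 .
\]
Thus $|\beta|\lesssim|x_t|$, which proves (3).

(4) The upper bound follows from (1) and Cauchy's estimate. For the lower bound, we compute
\[
\Bigl|\frac{dU_a}{dx}\Bigr|
=\frac{|a\cosh a\ell+O(1)|}{2|\sinh\ell|^2}\asymp a^3,
\qquad
\frac{d\tr M^a}{dx}=aU_a=O(a).
\]
By \eqref{eq:power}, the derivative of $M^aY_0$ with respect to $x$ has norm $\asymp a^3$. Its derivative with respect to $Y_0$ is bounded. So $\|v_{n+1}\|\ge ca^3|x_t|-C\|v_n\|$, and (3) finishes the proof.
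\end{proof}

\begin{proposition}
\label{prop:growth}
After increasing $n_0$, there is $\theta>1$ such that $\|v_n\|\gtrsim\theta^{\,n-k}\|v_k\|$ whenever $n\ge k\ge n_0$.
\end{proposition}

\begin{proof}
Let $q_n$ be the value of $Q(d\phi_t/dt)$ on the first triangle of the $n$-th fan. Then $q_n\lesssim\|v_n\|^2$, because $|\phi|\ge1$. Lemmas~\ref{lem:monotone} and~\ref{lem:window}, applied to the eight preceding edges, give $q_n\gtrsim\|v_n\|^2$. Applied to the eight following edges, they give $q_{n+8}\ge(1+c)q_n$. Since $q_n$ is non-decreasing, the assertion follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:riley}}
\label{sec:proof1}

By Lemmas~\ref{lem:accumulate} and~\ref{lem:admissible}, it is enough to bound the dimension of the set of admissible parameters. We divide this set into countably many pieces according to the values of $a_0,\dots,a_{n_0-1}$. Let $E$ be one piece. We bound its dimension by an absolute constant less than $2$.

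For $t\in E$, put $\delta_n=\delta_n(t)=1/\|v_n\|$. We write $D(t,\delta)$ for the disc of centre $t$ and radius $\delta$.

\begin{lemma}
\label{lem:linearize}
There are an absolute constant $\varepsilon_0\in(0,1)$ and an integer $n_1$ depending on $E$ such that, for $t\in E$, $n\ge n_1$ and $|z|\le\varepsilon_0\delta_n$,
\[
\|X_n(t+z)-X_n(t)-zv_n\|\lesssim|z|^2\|v_n\|^2 .
\]
\end{lemma}

\begin{proof}
Let $J_k$ be the derivative of $F_k$ at $X_k(t)$. We first show that
\begin{equation}
\label{eq:product}
\|J_{l-1}\cdots J_k\|\lesssim\|v_l\|/\|v_k\|\qquad(l\ge k\ge n_0).
\end{equation}
The maps $J_k$ preserve the flags $\CC v_k\subset\ker d\kappa\subset\CC^3$, so they are upper triangular in unitary bases adapted to these flags. In the product $J_{l-1}\cdots J_k$, the first diagonal entry has modulus $\|v_l\|/\|v_k\|$. The third has modulus $\asymp1$, since $\|d\kappa\|\asymp1$ at every $X_k$. The second has modulus $\asymp\|v_k\|/\|v_l\|$, since the determinant has modulus $1$.

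Now divide each $J_k$ by $\|v_{k+1}\|/\|v_k\|$. The resulting matrices have bounded entries, by Lemma~\ref{lem:fan}(1) and (4). Their first diagonal entries have modulus $1$. The products of their second diagonal entries, and of their third, decay exponentially by Proposition~\ref{prop:growth}. So each entry of a product of these matrices is bounded by a convergent single or double geometric series. This proves \eqref{eq:product}.

Put $e_k=X_k(t+z)-X_k(t)$. By Lemma~\ref{lem:fan}(1) and Cauchy's estimate,
\[
\|e_{k+1}-J_ke_k\|\lesssim(a_k^3\|e_k\|)^2\qquad\text{if }a_k^3\|e_k\|\le1 .
\]
Let $n_0\le l\le n$, and suppose that $\|e_k\|\le2|z|\|v_k\|$ for $n_0\le k<l$. Then $a_k^3\|e_k\|\lesssim|z|\|v_{k+1}\|\lesssim\varepsilon_0$. On $E$, the map $X_{n_0}$ is a fixed polynomial whose derivative is bounded below. So for small $\varepsilon_0$, \eqref{eq:product} gives
\[
\|e_l-zv_l\|\lesssim C_E|z|^2\|v_l\|
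+\sum_{k=n_0}^{l-1}\frac{\|v_l\|}{\|v_{k+1}\|}|z|^2\|v_{k+1}\|^2
\lesssim|z|^2\|v_l\|\,\|v_n\| ,
\]
provided that $n$ is so large that $\|v_n\|\ge C_E$. The right-hand side is at most $\varepsilon_0|z|\|v_l\|$. Hence the induction continues if $\varepsilon_0$ is small, and $l=n$ gives the lemma.
\end{proof}

\begin{lemma}
\label{lem:hole}
There are absolute constants $R_0,\varepsilon_1$ such that, for $t\in E$ and all large $n$, the disc $D(t,R_0\delta_n)$ contains the centre of a disc of radius $\varepsilon_1\delta_n$ disjoint from $\KK$.
\end{lemma}

\begin{proof}
Let $C_0\ge1$ be the constant in \eqref{eq:bounded}, and put $R_0=5C_0^2$ and $R=R_0+2$. We claim that $\|X_n\|\lesssim1$ on $D(t,R\delta_n)$.

Let $m<n$ be the largest index with $R\|v_m\|\le\varepsilon_0\|v_n\|$. For large $n$ we have $m\ge n_1$. By maximality, $\|v_{m+1}\|\gtrsim\|v_n\|$. So $n-m$ and $a_{m+1},\dots,a_{n-1}$ are bounded, by Proposition~\ref{prop:growth} and Lemma~\ref{lem:fan}(4). For $|z|\le R\delta_n$, Lemma~\ref{lem:linearize} gives
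\[
\|X_m(t+z)-X_m(t)\|\lesssim\|v_m\|/\|v_n\|\lesssim a_m^{-3}.
\]
Hence $X_{m+1}(t+z)$ is bounded, by Lemma~\ref{lem:fan}(1). The remaining maps $F_k$ are bounded in number and belong to a fixed finite set. This proves the claim.

Choose a coordinate $f$ of $X_n$ with $|f'(t)|\ge\|v_n\|/2$. If $|f|\ge1/2$ on $D(t,R_0\delta_n)$, then Cauchy's estimate for $1/f$ gives $|f'(t)|\le2C_0^2\|v_n\|/R_0$, which is false. Since $|f(t)|\ge1$, there is a point of this disc at which $|f|=1/2$. By the claim, $1/4<|f|<3/4$ on a disc of radius $\varepsilon_1\delta_n$ about that point. As $f$ is a value of the Markoff map, Lemma~\ref{lem:shimizu} shows that this disc misses $\KK$.
\end{proof}

These holes are useful only if the scales $\delta_n$ are not too sparse. The next lemma disposes of the parameters for which they are.

\begin{lemma}
\label{lem:sparse}
There is an absolute constant $K$ such that the set of $t\in E$ with $\delta_n(t)\le e^{-Kn}$ for infinitely many $n$ has dimension at most $3/2$.
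\end{lemma}

\begin{proof}
We may fix $a_0,\dots,a_{n_1-1}$. For a word $w=(a_0,\dots,a_{n-1})$ extending these, let $E_w$ be the set of $t\in E$ whose expansion begins with $w$. A \emph{cell} of $w$ is a disc $D(t,\varepsilon\delta_n(t))$ with $t\in E_w$, where $\varepsilon$ is a small absolute constant. By Lemma~\ref{lem:linearize} and Cauchy's estimate, the derivative of $X_n$ on this cell is $v_n(t)+O(\varepsilon\|v_n(t)\|)$. In particular, $\delta_n(t')\asymp\delta_n(t)$ for every $t'\in E_w$ in the cell.

We claim that, for each $a$, the part of $E_{wa}$ in this cell is covered by boundedly many cells of the word $wa$. By Lemma~\ref{lem:fan}(4), these have radius $\asymp a^{-3}\delta_n(t)$. So the claim is clear for $a<a_*$. Let $a\ge a_*$, and suppose that the part in question is non-empty. Lemma~\ref{lem:fan}(3), applied at one of its points, shows that the first coordinate $x$ of $X_n$ is injective on the cell and multiplies distances by $\asymp1/\delta_n(t)$, if $\varepsilon$ is small. By Lemma~\ref{lem:fan}(2), the part lies in boundedly many discs of radius $O(a^{-3}\delta_n(t))$. The claim follows.

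Start with finitely many cells at level $n_1$. Since $\sum a^{-3}<\infty$, induction gives a cover at level $n$ whose radii have sum at most $C_EC^n$, where $C$ is absolute. Each point with $\delta_n\le e^{-Kn}$ lies in one of these cells of radius $\lesssim e^{-Kn}$. The sum of the $3/2$-th powers of the radii of such cells is $\lesssim C_EC^ne^{-Kn/2}$. This is summable in $n$ if $K$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:riley}]
By Lemma~\ref{lem:sparse}, it remains to treat the set $E'$ of $t\in E$ with $\delta_n(t)>e^{-Kn}$ for all large $n$. We follow the mean porosity argument of Koskela and Rohde \cite{KR}.

Let $W$ range over the Whitney squares of $\CC-\KK$ that lie within distance $1$ of $\KK$. For $t\in E'$ and large $n$, the centre of the disc given by Lemma~\ref{lem:hole} lies in such a square $W$, of side $\asymp\delta_n$. The concentric dilate $\Lambda W$ contains $D(t,\delta_n)$, for an absolute constant $\Lambda$. By Proposition~\ref{prop:growth}, each $W$ arises from boundedly many $n$. Hence the function $\Phi=\sum_W1_{\Lambda W}$ satisfies
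\begin{equation}
\label{eq:phi}
\Phi\ge cN\quad\text{on }D(t,e^{-N}),\qquad\text{for all }N\ge N(t),
\end{equation}
where $c$ is absolute.

Let $\mathcal M$ be the Hardy--Littlewood maximal operator. For $f\ge0$, $p\ge2$ and $1/p+1/p'=1$,
\[
\int\Phi f\lesssim\sum_W\int_W\mathcal Mf\lesssim\|\mathcal Mf\|_{p'}\lesssim p\,\|f\|_{p'} .
\]
So $\|\Phi\|_p\lesssim p$, and $e^{c'\Phi}$ is locally integrable for an absolute $c'>0$. By \eqref{eq:phi}, for each $N_0$ the $e^{-N}$-neighbourhood of $\{t\in E':N(t)\le N_0\}$ has area $O(e^{-cc'N})$. This set therefore has dimension at most $2-cc'$, and so does $E'$.
\end{proof}

\section{Short markings and an invariant measure}
\label{sec:measure}

We now turn to a closed surface $S$ of genus $g\ge2$. From here on, constants may depend on $g$ and on choices already made.

Embed $\XX$ in an affine space by finitely many trace functions, and let $\|\cdot\|$ be the Euclidean norm. Each mapping class acts on $\XX$ as the restriction of a polynomial map of that space. The top exterior power of Goldman's holomorphic symplectic form \cite{Goldman} defines a measure $\mu$ in the Lebesgue class. It is invariant under the orientation-preserving mapping class group, in which we fix a torsion-free subgroup $\Gamma$ of finite index.

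For $\rho\in\AH$, let $N_\rho$ be the marked hyperbolic $3$-manifold. For $\psi\in\Gamma$, the manifolds $N_{\psi\rho}$ and $N_\rho$ are the same, with different markings.

The characters with a parabolic element lie in countably many proper subvarieties, and so form a null set. Let $\DD$ be the set of points of $\AH-\QF$ without parabolics. By Bonahon \cite{Bonahon}, $\DD=\DD_1\cup\DD_2$, where $N_\rho\cong S\times\mathbb R$ has exactly $i$ degenerate ends for $\rho\in\DD_i$. We have to show that $\mu(\DD)=0$.

A \emph{Lipschitz surface} in $N_\rho$ is a pair $(Y,f)$, where $Y$ is a point of the Teichm\"uller space $\Teich$ and $f:Y\to N_\rho$ is a $1$-Lipschitz map in the homotopy class of the marking. We use the following known facts.

\begin{lemma}
\label{lem:facts}
Let $\rho\in\DD$.
\begin{enumerate}
\item[(1)] Each degenerate end of $N_\rho$ is exited by a sequence of Lipschitz surfaces. These can be chosen so that any two of them, in the same end or in different ends, are joined by a continuous family of Lipschitz surfaces.
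\item[(2)] Every sequence in $\AH$ that converges to $\rho$ converges strongly.
\item[(3)] If $\rho\in\DD_2$, then every holomorphic map from a ball to $\AH$ that takes the value $\rho$ is constant.
\end{enumerate}
\end{lemma}

For (1), one uniformizes the simplicial hyperbolic surfaces of Bonahon and Canary \cite{Bonahon, Canary}, as in \cite[Section~4]{Brock}. Assertion (2) is due to Thurston; see \cite{AC, Canary}. In (3), the groups are quasiconformally conjugate by \cite{Sullivan2}, and hence conjugate by Sullivan's rigidity theorem \cite{Sullivan1}.

Put $m=3g-3$. There are a constant $L$, finitely many pants decompositions $P=\{\gamma_1,\dots,\gamma_m\}$, and closed sets $\Sieg_P\subset\Teich$ with the following properties \cite[Section~6.6]{Buser}.
\begin{itemize}
\item On $\Sieg_P$, the curves $\gamma_i$ have length at most $L$ and bounded twist angles.
\item The $\Gamma$-translates of $\Sieg=\bigcup_P\Sieg_P$ form a locally finite cover of $\Teich$.
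\item The set $\Sigma=\{\psi\in\Gamma:\psi\Sieg\cap\Sieg\ne\emptyset\}$ is finite.
\end{itemize}

Let $\Omega_P$ be the set of characters $\rho$ that are irreducible on each pair of pants of $P$ and satisfy
\[
0<\ell_\rho(\gamma_i)\le L\quad(1\le i\le m),\qquad
\|\rho\|\le C_1\Bigl(1+\max_i\frac1{\ell_\rho(\gamma_i)}\Bigr)^{C_1}.
\]
Here $\ell_\rho$ is the real translation length, and $C_1$ is a large constant. Put $\Omega=\bigcup_P\Omega_P$.

\begin{lemma}
\label{lem:omega}
If $C_1$ is large enough, then the following hold.
\begin{enumerate}
\item[(1)] If $\rho\in\DD$, $(Y,f)$ is a Lipschitz surface in $N_\rho$, and $\psi Y\in\Sieg_P$, then $\psi\rho\in\Omega_P$.
\item[(2)] $\int_\Omega\log(2+\|\rho\|)\,d\mu<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $\psi=1$. On $\Sieg_P$, a fixed closed curve crosses the collars of the $\gamma_i$ a bounded number of times, with bounded twisting. So its length is $\lesssim1+\log(1+\max_i1/\ell_Y(\gamma_i))$. Since $\ell_\rho\le\ell_Y$ for all closed curves, (1) follows.

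(2) We use complex Fenchel--Nielsen coordinates in the form given in \cite{Kabaya}. These are the eigenvalues $e_i$ of $\rho(\gamma_i)$, with $|e_i|>1$, and the exponentials $u_i$ of the complex twists. They determine a character in $\Omega_P$ up to finitely many choices of lift. By Wolpert's formula and analytic continuation (see \cite{Goldman}), $\mu$ is a constant multiple of the Haar measure of $(\CC^*)^{2m}$ in these coordinates.

Let $\beta_i$ be a simple loop that meets $\gamma_i$ essentially and misses the other curves of $P$. Then $\tr^2\rho(\beta_i)$ is a Laurent polynomial in $u_i$ alone. It has both positive and negative powers, and its coefficients are rational functions of $e=(e_1,\dots,e_m)$. Put
\[
h(e)=1+\sum_i\bigl|\log\log|e_i|\bigr|+\sum_q\bigl|\log|q(e)|\bigr| ,
\]
where $q$ runs over all the non-zero coefficients. On $\Omega_P$ we have $\log(2+\|\rho\|)\lesssim h(e)$. As $\tr\rho(\beta_i)$ is a polynomial in the coordinates of $\rho$, we also have $\bigl|\log|u_i|\bigr|\lesssim h(e)$. So the integral over $\Omega_P$ is at most a constant times the integral of $h^{m+1}$ over the region $1<|e_i|\le\exp(L/2)$. The latter is finite, because $h$ has only logarithmic singularities.
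\end{proof}

\begin{lemma}
\label{lem:wandering}
Let $W\subset\DD$ be a Borel set such that $\{\psi\in\Gamma:\psi\rho\in W\}$ is finite for every $\rho$. Then $\mu(W)=0$.
\end{lemma}

\begin{proof}
Let $\rho\in\DD$. Loops of length at most $L$ in a fixed non-trivial free homotopy class lie in a compact subset of $N_\rho$. So the surfaces exiting a degenerate end lie in infinitely many different translates of $\Sieg$. By Lemma~\ref{lem:omega}(1), $\psi\rho\in\Omega$ for infinitely many $\psi$.

Let $W_k$ be the set of points of $W$ for which the finite set in the statement has at most $k$ elements. By the invariance of $\mu$,
\[
\int_{W_k}\#\{\psi:\psi\rho\in\Omega\}\,d\mu
=\sum_\psi\mu(\psi W_k\cap\Omega)\le k\,\mu(\Omega)<\infty .
\]
The integrand is infinite everywhere, so $\mu(W_k)=0$ for all $k$.
\end{proof}

\begin{corollary}
\label{cor:single}
We have $\mu(\DD_1)=0$.
\end{corollary}

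\begin{proof}
The conformal boundary defines an equivariant map $\DD_1\to\Teich$, which is continuous by Lemma~\ref{lem:facts}(2). Since $\Gamma$ acts properly discontinuously on $\Teich$, Lemma~\ref{lem:wandering} applies to the preimage of each compact set.
\end{proof}

\section{Returns of doubly degenerate groups}
\label{sec:returns}

In this section and the next, we suppose that $\mu(\DD_2)>0$ and derive a contradiction. Points with non-trivial stabilizer in $\Gamma$ form a null set. So we can choose $\rho_0\in\DD_2$ with trivial stabilizer, each of whose neighbourhoods meets $\DD_2$ in a set of positive measure.

Fix a compact core $R\cong S\times[0,1]$ of $N_{\rho_0}$ whose boundary components are at distance at least $2$. Fix $\varepsilon>0$ so that $2\varepsilon$ is less than the Margulis constant and $R$ lies in the $2\varepsilon$-thick part.

By strong convergence, any given compact subset of $N_{\rho_0}$ embeds in $N_\rho$ for all $\rho\in\AH$ near $\rho_0$. The embeddings preserve the markings, depend continuously on $\rho$, and tend to an isometry as $\rho\to\rho_0$. Let $R(\rho)$ be the image of $R$. It is $\varepsilon$-thick, it separates the two ends of $N_\rho$, and every path across it has length at least $1$.

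Let $d_\varepsilon$ be the pseudo-distance on $N_\rho$ for which paths in the $\varepsilon$-thin part have length zero. We recall two standard facts \cite{Bonahon, Thurston}. The image of a Lipschitz surface has bounded $d_\varepsilon$-diameter. An essential loop of length at most $L$ is at bounded $d_\varepsilon$-distance from its geodesic representative.

\begin{lemma}
\label{lem:local}
There are a neighbourhood $V$ of $\rho_0$ in $\DD_2$ and a finite set $F\subset\Gamma$ such that the following hold for $\rho\in V$.
\begin{enumerate}
\item[(1)] If a Lipschitz surface $(Y,f)$ meets $R(\rho)$ and $\psi Y\in\Sieg$, then $\psi\in F$.
\item[(2)] If $\psi\ne1$ and $\psi\rho\in V$, then $R(\psi\rho)$ is disjoint from $R(\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The manifold $N_{\rho_0}$ has no cusps, so bounded $d_{2\varepsilon}$-neighbourhoods of $R$ are relatively compact. Hence, for small $V$, every Lipschitz surface that meets $R(\rho)$ lies in the image of a fixed compact set $Z\subset N_{\rho_0}$. The same is true of every $R(\psi\rho)$ that meets $R(\rho)$, since its diameter is bounded.

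In (1), it follows that the injectivity radius of $Y$ is bounded below. So $\psi Y$ lies in a fixed compact part of $\Sieg$. Fix a finite set of curves that fills $S$. In both (1) and (2), the images of these curves under $\psi^{-1}$ are represented by loops of bounded length in $Z$. This leaves only a finite set $F$ of possibilities for $\psi$. Finally, shrink $V$ so that $\psi V\cap V=\emptyset$ for all $\psi\in F-\{1\}$.
\end{proof}

Fix a \emph{compact} set $U\subset V$ with $\mu(U)>0$. For $\rho\in U$, a \emph{return} is an element $\psi\in\Gamma$ with $\psi\rho\in U$. The corresponding regions $R(\psi\rho)\subset N_\rho$ are disjoint and locally finite, and each separates the two ends. So they are linearly ordered, from the negative end to the positive end. This order, like the other data below, depends on $\rho$ in a Borel manner, by strong convergence.

The points $\rho\in U$ for which $R(\rho)$ is the first or the last region form a null set, by Lemma~\ref{lem:wandering}. Hence, for almost every $\rho\in U$, the returns form a sequence $(\psi_n)_{n\in\ZZ}$ with $\psi_0=1$. Put $R_n=R(\psi_n\rho)$. Then
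\begin{equation}
\label{eq:apart}
d_\varepsilon(R_k,R_n)\ge|n-k|-1 .
\end{equation}
Define $T\rho=\psi_1\rho$. This map is an almost everywhere defined bijection of $U$, given piecewise by elements of $\Gamma$. So it preserves the finite measure $\mu|_U$, and $T^n\rho=\psi_n\rho$.

Between two returns the manifold may have arbitrarily thin parts. The following proposition shows that they cost only a finite amount on average.

\begin{proposition}
\label{prop:cost}
There is a non-negative function $b\in L^1(U,\mu)$ such that, for almost every $\rho\in U$ and all $\rho'\in\XX$,
\[
\|\rho'-\rho\|\le e^{-b(\rho)}\ \Longrightarrow\
\|\psi_1\rho'-\psi_1\rho\|\le e^{b(\rho)}\|\rho'-\rho\| .
\]
The same implication, with the same number $b(\rho)$, holds for the map $\psi_1^{-1}$ at the point $T\rho$.
\end{proposition}

\begin{proof}
Let $H(\rho)\subset N_\rho$ be the compact region bounded by $R_0$ and $R_1$, including both. By Lemma~\ref{lem:facts}(1), a continuous family of Lipschitz surfaces $(Y_s,f_s)$ passes from the negative side of $R_0$ to the positive side of $R_1$. Restrict it to the interval from the last time it meets $R_0$ to the first time, no earlier than that, at which it meets $R_1$. All the remaining surfaces meet $H(\rho)$.

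Cover the path $Y_s$ by translates of $\Sieg$. We obtain distinct elements $\theta_1,\dots,\theta_k\in\Gamma$ such that $\theta_{i+1}\theta_i^{-1}\in\Sigma$, each $\theta_i^{-1}\Sieg$ meets the path, and the first and last of these translates contain its endpoints. By Lemma~\ref{lem:local}(1), both $\theta_1$ and $\theta_k\psi_1^{-1}$ belong to $F$. Thus $\psi_1$ is a product of elements of the finite symmetric set $\Sigma\cup F\cup F^{-1}$. The partial products carry $\rho$ successively to $\theta_1\rho,\dots,\theta_k\rho,T\rho$.

Each element of this finite set is a polynomial map. On the unit ball about a point $\sigma$, its Lipschitz constant is therefore at most $(2+\|\sigma\|)^C$. So both assertions hold for any function $b$ with
\begin{equation}
\label{eq:cost}
b(\rho)\ge C\Bigl(1+\sum_{i=1}^k\log(2+\|\theta_i\rho\|)\Bigr).
\end{equation}

By Lemma~\ref{lem:omega}(1), each $\theta_i\rho$ lies in some $\Omega_P$. Moreover, the first curve $\gamma_1$ of this $P$, read in the marking of $\theta_i\rho$, has length at most $L$ on a surface that meets $H(\rho)$. So its geodesic representative lies within a bounded $d_\varepsilon$-distance $C_2$ of $H(\rho)$. Define $b(\rho)$ by the right-hand side of \eqref{eq:cost}, with the sum extended over all pairs $(\theta,P)$ such that $\theta\rho\in\Omega_P$ and this geodesic lies within $d_\varepsilon$-distance $C_2$ of $H(\rho)$.

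Now fix $P$ and $\sigma\in\Omega_P$. By \eqref{eq:apart}, the geodesic representing $\gamma_1$ in $N_\sigma$ is within $d_\varepsilon$-distance $C_2$ of only boundedly many of the regions $H(\theta^{-1}\sigma)$, where $\theta^{-1}\sigma\in U$. Changing variables to $\sigma=\theta\rho$ in each term, we obtain
\[
\int_Ub\,d\mu\lesssim\mu(U)+\sum_P\int_{\Omega_P}\log(2+\|\sigma\|)\,d\mu .
\]
This is finite by Lemma~\ref{lem:omega}(2).
\end{proof}

The next proposition is a linear form of the inflexibility theorems of \cite{McMullen, BB}. Compare also \cite{Kapovich}.

\begin{proposition}
\label{prop:expand}
For almost every $\rho\in U$, every $v\in T_\rho\XX$ and every $n\ge1$,
\[
\|d\psi_n(v)\|+\|d\psi_{-n}(v)\|\gtrsim e^{cn}\|v\| .
\]
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the flat $\mathfrak{sl}(2,\CC)$-bundle over $N=N_\rho$, with its canonical Hermitian metric. Then $T_\rho\XX=H^1(N;\mathcal E)$. Let $|v|_k$ be the infimum of the $L^2$-norms on $R_k$ of the closed $1$-forms representing $v$. The region $R_k$ is a copy of $R$ whose metric and flat bundle range over a compact family, parametrized by $\psi_k\rho\in U$. Hence
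\begin{equation}
\label{eq:norms}
|v|_k\asymp\|d\psi_k(v)\| .
\end{equation}

By the Weitzenb\"ock formula of Matsushima and Murakami \cite{MM}, the Laplacian on $\mathcal E$-valued forms is the sum of a non-negative operator and a pointwise operator. The latter is positive definite in every degree; see \cite[Lemma~4.1]{BV}. Since $N$ is complete, $D=d+d^*$ is self-adjoint on $L^2$, and so $\|D^{-1}\|\le1/c_0$ for an absolute constant $c_0$. In particular, every closed $L^2$-form is exact.

If $h$ is a bounded Lipschitz function, then $e^hDe^{-h}-D$ has norm at most $\sup|dh|$. So $e^hD^{-1}e^{-h}$ has norm at most $2/c_0$ whenever $|dh|\le c_0/2$. Taking for $h$ a truncation of $-\frac{c_0}{2}\dist(\cdot,R_0)$, we get
\begin{equation}
\label{eq:decay}
\|D^{-1}\beta\|_{L^2(R_0)}\lesssim
\exp\Bigl(-\frac{c_0}{2}\dist(R_0,\operatorname{supp}\beta)\Bigr)\|\beta\|_{L^2}
\end{equation}
for every compactly supported form $\beta$.

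Choose a closed $1$-form $\alpha$ on $N$ representing $v$, whose $L^2$-norms on $R_{\pm n}$ are at most $2|v|_{\pm n}$. This is possible because we may add exact forms independently near these two disjoint regions. Choose a compactly supported function $\chi$ that equals $1$ between $R_{-n}$ and $R_n$, with $d\chi$ bounded and supported in $R_{-n}\cup R_n$.

Put $\beta=d(\chi\alpha)=d\chi\wedge\alpha$ and $\eta=D^{-1}\beta$. Since $\beta$ is closed, $\eta=d^*D^{-2}\beta$ is a $1$-form with $d\eta=\beta$. Thus $\chi\alpha-\eta$ is a closed $L^2$-form, and hence is exact. So $\eta$ represents $v$ on $R_0$. By \eqref{eq:apart} and \eqref{eq:decay},
\[
|v|_0\lesssim e^{-c_0n/2}\bigl(|v|_n+|v|_{-n}\bigr).
\]
The proposition now follows from \eqref{eq:norms}.
\end{proof}

\section{Proof of Theorem~\ref{thm:qf}}
\label{sec:proof2}

By Corollary~\ref{cor:single}, it suffices to reach a contradiction from the assumption $\mu(\DD_2)>0$ made in Section~\ref{sec:returns}.

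For $\rho\in U$, put $b_n=b(T^n\rho)+b(T^{-n-1}\rho)$. Apply Birkhoff's theorem for $T$ and $T^{-1}$ to the functions $b\cdot1_{\{b>K\}}$, whose integrals tend to $0$ as $K\to\infty$. It shows that almost every $\rho$ satisfies
\begin{equation}
\label{eq:birkhoff}
\lim_{K\to\infty}\ \limsup_{n\to\infty}\ \frac1n\sum_{k<n,\ b_k>K}b_k=0 .
\end{equation}
Fix such a point $\rho$ that is also a Lebesgue density point of $\AH$. We may assume that Propositions~\ref{prop:cost} and~\ref{prop:expand} hold along its $T$-orbit.

Let $z\mapsto\rho_z$ be a holomorphic chart of $\XX$, defined near the ball $|z|\le1$, that sends $z=0$ to $\rho$. Put
\[
M_n(r)=\max_{\pm}\ \sup_{|z|\le r}\|\psi_{\pm n}\rho_z-\psi_{\pm n}\rho\|,
\qquad
r_n=\sup\{r\le1:M_n(r)\le1\}.
\]
By Cauchy's estimate and Proposition~\ref{prop:expand},
\begin{equation}
\label{eq:fast}
r_n\lesssim e^{-cn}.
\end{equation}
We shall show that the density of $\AH$ at $\rho$ forces $r_n$ to decay more slowly than this.

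\begin{lemma}
\label{lem:constant}
For every $0<\eta<1$, we have $M_n(\eta r_n)\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
The holomorphic maps $z\mapsto\psi_{\pm n}\rho_{r_nz}$ are uniformly bounded on the unit ball. Let $\Psi$ be a locally uniform limit along a subsequence, for either choice of sign. Then $\Psi(0)\in U$, because $U$ is compact.

Suppose that $\Psi(z_0)\notin\AH$ for some $z_0$. The set $\AH$ is closed and invariant. So $\rho_{r_nz}\notin\AH$ for all $z$ in a fixed neighbourhood of $z_0$ and for infinitely many $n$. Since $r_n\to0$, this contradicts the choice of $\rho$ as a density point.

Thus $\Psi$ takes its values in $\AH$. By Lemma~\ref{lem:facts}(3) it is constant, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qf}]
By Proposition~\ref{prop:cost}, if $M_n(r)\le e^{-b_n}$, then $M_{n+1}(r)\le1$, and hence $r_{n+1}\ge r$. Fix $K$ and $\eta<1$, and let $n$ be large. We distinguish two cases.

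\medskip
\noindent\textbf{Case 1.} $b_n\le K$. By Lemma~\ref{lem:constant}, we have $M_n(\eta r_n)\le e^{-K}$. So $r_{n+1}\ge\eta r_n$.

\medskip
\noindent\textbf{Case 2.} $b_n>K$. By the Schwarz lemma, we have $M_n(e^{-b_n}r_n)\le e^{-b_n}$. So $r_{n+1}\ge e^{-b_n}r_n$.

\medskip
Combining the two cases, we obtain
\[
\limsup_{n\to\infty}\frac1n\log\frac1{r_n}
\le\log\frac1\eta+\limsup_{n\to\infty}\frac1n\sum_{k<n,\ b_k>K}b_k .
\]
Let $\eta\to1$ and $K\to\infty$. By \eqref{eq:birkhoff}, the right-hand side tends to $0$. This contradicts \eqref{eq:fast}. Hence $\mu(\DD_2)=0$, and the theorem is proved.
\end{proof}

\end{document}
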